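\documentclass[reqno,12pt]{amsart}

\parskip = \medskipamount
\usepackage{amssymb}
\usepackage[margin=1.25in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\partial}
\newcommand{\cl}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ch}{\operatorname{Ch}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[CMCs in Homogeneous Manifolds]{Constant Mean Curvature Min-Max Theory in Non-compact Homogeneous Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

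\begin{abstract}
Let $X$ be a simply connected, non-compact, homogeneous Riemannian manifold of dimension $3\le n+1\le 7$, and let $c>0$. We prove that $X$ contains a closed, embedded hypersurface of constant mean curvature $c$ if and only if $c$ is larger than the Cheeger constant of $X$. The hypersurfaces are found with Mazurowski's cutoff and monotonicity method for min-max in non-compact spaces. Since $X$ need not admit dilations, the required volume bound comes from a new argument, in which a domain is intersected with its own images under isometries.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{CMC Hypersurfaces in Homogeneous Manifolds}
A Riemannian manifold $X^{n+1}$ is homogeneous if its isometry group acts transitively. The basic existence problem for soap bubbles in such a space is the following:
\begin{itemize}
\item[] For which $c>0$ does $X$ contain a closed, embedded hypersurface of constant mean curvature $c$?
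\end{itemize}
We call a hypersurface of constant mean curvature $c$ a $c$-CMC. Mean curvature always means the sum of the principal curvatures. Thus the answer is $c>0$ in Euclidean space and $c>n$ in hyperbolic space.

When the isotropy group is large, the problem reduces to an ODE. See for example Hsiang--Hsiang \cite{HH}, Hsiang \cite{Hs}, and Tomter \cite{To}. In general, however, $X$ may be a Lie group with a left invariant metric and no rotational symmetry. In dimension three, this case was treated by Daniel--Mira \cite{DM} and Meeks \cite{Me} for $\operatorname{Sol}_3$, and then in general by Meeks, Mira, P\'erez, and Ros \cite{MMPR1}, \cite{MMPR2}. They proved that a homogeneous $X$ diffeomorphic to $\R^3$ contains an immersed $c$-CMC sphere precisely when $c$ exceeds the Cheeger constant
\[
\Ch(X)=\inf\left\{\frac{\area(\bd \Omega)}{\operatorname{Vol}(\Omega)}:\ \Omega\subset X \text{ a compact smooth domain}\right\}.
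\]
They also proved that this sphere is unique up to isometry. It is conjectured to be embedded; see \cite{MP}.

These arguments depend on the Gauss map of a two dimensional sphere and have no counterpart in higher dimensions. Isoperimetric regions provide some closed CMCs in every homogeneous space, but their mean curvatures may skip an interval wherever the isoperimetric profile has a corner. The min-max theory of Zhou and Zhu \cite{ZZ}, \cite{ZZ1} does prescribe the mean curvature, but it requires a closed ambient manifold. Mazurowski \cite{Maz} introduced a way to apply it in Euclidean and asymptotically flat spaces. Further non-compact results have been obtained by Stryker \cite{Sty}, Mazurowski--Zhu \cite{MZ}, and Dey, Chambers, Liokumovich, Zhou, and Zhu \cite{DCLZZ}. They concern manifolds of finite volume, or manifolds which resemble a space form at infinity.

Our main result answers the question above in the dimensions where min-max hypersurfaces are smooth.

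\begin{theorem}
\label{main}
Let $X$ be a simply connected, non-compact, homogeneous Riemannian manifold of dimension $3\le n+1\le 7$. For every $c>\Ch(X)$, there is a compact domain in $X$ whose boundary is a smooth, embedded $c$-CMC.
\end{theorem}

There is no assumption on the curvature of $X$ or on the structure of its isometry group. For instance, the theorem applies to every left invariant metric on every simply connected, non-compact Lie group in these dimensions.

To our knowledge the theorem is new even for $n+1=3$, because the spheres in \cite{MMPR2} are only shown to be Alexandrov embedded. In contrast to \cite{MMPR2}, we do not control the topology. Meeks and P\'erez \cite{MP} also conjecture that spheres are the only closed, Alexandrov embedded CMCs in a homogeneous $X$ diffeomorphic to $\R^3$. By Theorem \ref{main} and \cite{MMPR2}, that conjecture implies the embeddedness conjecture.

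\subsection{The Critical Mean Curvature}
The range of $c$ in Theorem \ref{main} cannot be enlarged, even if immersed hypersurfaces are allowed. This holds in all dimensions.

\begin{theorem}
\label{main2}
Let $\Sigma$ be a closed, immersed hypersurface in a connected, non-compact, homogeneous Riemannian manifold $X$. Then $\max_\Sigma |H|\ge \Ch(X)$. If $\Sigma$ is a $c$-CMC with $c>0$, then $c>\Ch(X)$.
\end{theorem}

The infimum of $\max_\Sigma|H|$ over all closed, immersed hypersurfaces is known as the critical mean curvature of $X$. Theorems \ref{main} and \ref{main2} show that it equals $\Ch(X)$ for all the spaces in Theorem \ref{main}. In dimension three this identity is due to Meeks, Mira, P\'erez, and Ros \cite{MMPR1}.

\subsection{Outline of Proof}
We look for a critical point of $A^c(\Omega)=\area(\bd\Omega)-c\operatorname{Vol}(\Omega)$ at the mountain pass level $\omega(c)$. The general scheme is taken from \cite{Maz}. There the functional is cut off outside a large ball so that it has barriers. Struwe's monotonicity trick \cite{Struwe}, applied to the cutoff, then shows that the min-max solution carries little weight in the transition region. The parameter is selected so that the \emph{logarithmic} derivative of the width is bounded, which is what makes the errors from the cutoff harmless.

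We apply this scheme with a constant $a$ slightly larger than $c$, chosen so that $(a-c)|\omega'(a)|$ is small. The outcome is a sequence of compact domains $\Omega_j$ whose mean curvature is strictly larger than $c$ and tends to $c$, and which satisfy $A^c(\Omega_j)\le\omega(c)+o(1)$.

It remains to bound the volume of $\Omega_j$. In \cite{Maz} this is done by differentiating along dilations, which are not available here. We use isometries instead. Since $H>c$, intersecting $\Omega_j$ with a connected family of its isometric images can only decrease $A^c$. Suppose the volumes diverge. A second monotonicity argument then gives large subsets $E_j\subset \Omega_j$, with the same intersection property, whose energy cannot be decreased much by passing to a further large subset. The boundaries of the sets $E_j$ converge to complete, non-compact $c$-CMCs. Using $c>\Ch(X)$, we find limits which cross all of their distinct nearby images. Intersecting with these images creates a corner, and rounding the corner saves a definite amount of energy. This is a contradiction. Unions and intersections of translates are a familiar tool in the study of plane-like minimizers; see Bangert \cite{Ba} and Caffarelli--de la Llave \cite{CL}. The study of Killing fields on a non-compact limit of closed CMCs goes back to \cite{Me} and \cite{MMPR2}.

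With the volume bound in hand, we obtain an almost embedded $c$-CMC with energy at most $\omega(c)$. If it touched itself, we could build a mountain pass path below the level $\omega(c)$. Bellettini and Workman \cite{BW} proved embeddedness by an argument of this type under positive Ricci curvature. Here the isometries take the place of the curvature assumption.

\subsection{Organization}
Section \ref{back} fixes notation and states the results we quote from min-max theory. Section \ref{barriers} develops the sliding barriers and proves Theorem \ref{main2}. Section \ref{cmc} proves Theorem \ref{main}.

\section{Background and Notation}
\label{back}

Throughout, $(X^{n+1},g)$ is a connected, non-compact, homogeneous manifold with a base point $o$. Let $G$ be the identity component of its isometry group. We identify the Lie algebra $\mathfrak g$ with the space of Killing fields and fix an inner product on it. Note that $X$ has bounded geometry and infinite volume.

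Let $\mathcal C(X)$ be the collection of bounded Caccioppoli sets. Write $P(E)$ for the perimeter of $E$, $P(E;U)$ for the perimeter in an open set $U$, and $|E|$ for the volume. For a function $h$ put
\[
A^h(E)=P(E)-\int_E h.
\]
This functional is lower semicontinuous in $L^1$ and satisfies
\begin{equation}
\label{submod}
A^h(E\cap F)+A^h(E\cup F)\le A^h(E)+A^h(F).
\end{equation}
By the isoperimetric inequality for small volumes, for each constant $c$ we have
\begin{equation}
\label{small}
A^c(E)\ge \tfrac12 P(E)\ge C^{-1}|E|^{n/(n+1)}\quad\text{when $|E|$ is small.}
\end{equation}

Mean curvature is computed with the outward normal $\nu$, so that small balls have $H>0$. A hypersurface with $H=h$ is called an $h$-PMC. The Jacobi operator of a CMC is $J=\Delta+|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)$. For $Z\in\mathfrak g$, the function $u_Z=\la Z,\nu\ra$ satisfies $Ju_Z=0$.

\begin{defn}
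A non-empty, bounded, open set $\Omega$ is an \emph{almost embedded domain} if $\bd\Omega$ is a smooth, closed, immersed hypersurface, which is embedded outside a set of measure zero and is locally an ordered union of embedded sheets.
\end{defn}

Suppose that $H>0$ on such a boundary. By the maximum principle, exactly two sheets meet at each touching point, and it is the complement of $\Omega$ that lies between them. Thus $\cl\Omega$ is the image of an immersed compact manifold with boundary, and pushing the boundary slightly inward gives a smooth domain.

\begin{defn}
A \emph{path} is an $L^1$-continuous family $\{E_t\}_{t\in[0,1]}$ of Caccioppoli sets, all contained in one compact set. For $c>\Ch(X)$, the \emph{width} is
\[
\omega(c)=\inf\Big\{\sup_{t\in[0,1]} A^c(E_t):\ \{E_t\} \text{ is a path with } E_0=\emptyset,\ A^c(E_1)<0\Big\}.
\]
\end{defn}

Since $c>\Ch(X)$, some smooth domain has negative energy. Sweeping it out shows that $\omega(c)<\infty$. Also $\omega(c)>0$ by (\ref{small}), and $\omega$ is non-increasing.

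We quote two results from the theory of Zhou and Zhu, both for $3\le n+1\le 7$. Call a function $h$ on a closed Riemannian manifold \emph{admissible} if it is a Morse function, zero is a regular value of $h$, and zero is a regular value of the mean curvature of $\{h=0\}$. Such functions belong to the class $\mathcal S(g)$ of \cite{ZZ1} and \cite{Z}. Index and stability are understood in the weak sense of \cite[Section 2]{Z}, that is, with respect to ambient deformations.

\begin{theorem}[{\cite{ZZ1}, \cite[Theorems 1.7 and 3.1]{Z}}]
\label{zz}
Let $h$ be admissible on a closed, connected Riemannian manifold $N^{n+1}$. Suppose $A^h(E_1)<0$, and let $L$ be the infimum of $\sup_t A^h(E_t)$ over paths from $\emptyset$ to $E_1$. Suppose that $L>0$ and $L\ne A^h(N)$. Then there is an almost embedded domain $\Omega$ with $A^h(\Omega)=L$, whose boundary is an $h$-PMC of index at most one.
\end{theorem}

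\begin{theorem}[{\cite[Section 2]{Z}}]
\label{cpt}
The following hold for boundaries of almost embedded domains.
\begin{itemize}
\item[(i)] An $h$-PMC of index at most one is stable in at least one of any two disjoint open sets. If it is stable in a small ball, then its second fundamental form in the concentric half ball is bounded in terms of the radius, its area in the ball, and bounds on the metric and $h$.
\item[(ii)] Let $\bd\Omega_j$ be $h_j$-PMCs for metrics $g_j$, with bounded area and index at most one, where the $\Omega_j$ lie in a fixed compact set. Suppose that $g_j\to g_\infty$ and $h_j\to h_\infty>0$ smoothly near the Hausdorff limit of $\bd\Omega_j$. Then a subsequence of $\Omega_j$ converges in $L^1$ to an almost embedded domain whose boundary is an $h_\infty$-PMC for $g_\infty$.
\end{itemize}
\end{theorem}

\begin{rem}
Paths which are merely $L^1$-continuous give the same number $L$ as the $\mathbf F$-continuous paths of \cite{Z}, by the discretization and interpolation theorems in \cite[Section 5]{Z17} and \cite[Section 1]{Z}. The normalization $\int_N h\ge 0$ in \cite{Z} serves to exclude $\Omega=N$, which we exclude by assuming $L\neq A^h(N)$. The proof of Theorem \ref{cpt}(ii) is local and allows the metrics to vary; it is used in this form in \cite{Maz}.
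\end{rem}

\section{Barriers in Homogeneous Manifolds}
\label{barriers}

\subsection{Sliding}
The dimension is arbitrary in this section.

\begin{defn}
A closed set $E\subset X$ is a \emph{$c$-supersolution} if there is an open set $O\supset E$ such that $A^c(F\cap E)\le A^c(F)$ for all $F\in\mathcal C(X)$ with $\cl F\subset O$. A bounded open set $T$ is a \emph{$c$-subsolution} if there is a compact set $K\subset T$ such that $A^c(F\cup T)\le A^c(F)$ for all $F\in \mathcal C(X)$ with $F\supset K$.
\end{defn}

A smooth closed domain with $H>c$, compact or not, is a $c$-supersolution. This follows from the divergence theorem applied to the gradient of the distance to the domain.

\begin{lem}
\label{tube}
Let $\Sigma$ be a closed, immersed hypersurface with $|H|<c$, and let $d=\dist(\cdot,\Sigma)$. Then $T=\{d<r\}$ is a $c$-subsolution for almost every small $r>0$.
\end{lem}

\begin{proof}
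The nearby parallel hypersurfaces on both sides of $\Sigma$ have $|H|<c$. Hence on a set $\{0<d<\eps\}$, the function $d$ is locally a minimum of uniformly smooth functions with Laplacian less than $c$. So $d$ is semiconcave there and $\Delta d\le c$ as a measure. Take $K=\{d\le r/2\}$. For almost every $r<\eps$ the outer normal trace of $\nabla d$ on $\bd T$ is $1$. If $F\supset K$, the divergence theorem for $\nabla d$ on $T\setminus F$ then gives $P(F\cup T)-P(F)\le c|T\setminus F|$.
\end{proof}

\begin{lem}
\label{slide}
Let $\mathcal K\subset G$ be a compact, connected set containing the identity, and let $F\in\mathcal C(X)$.
\begin{itemize}
\item[(i)] If $E$ is a $c$-supersolution and $F\subset E$, then $A^c\big(F\cap\bigcap_{\gamma\in \mathcal K}\gamma E\big)\le A^c(F)$.
\item[(ii)] If $T$ is a $c$-subsolution and $F\supset T$, then $A^c\big(F\cup\bigcup_{\gamma\in \mathcal K}\gamma T\big)\le A^c(F)$.
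\end{itemize}
\end{lem}

\begin{proof}
The set $D=E\cap \mathcal K^{-1}\cl F$ is a compact subset of $O$. Choose a neighborhood $\mathcal U$ of the identity with $\mathcal UD\subset O$. Since $\mathcal K$ is connected, it contains a dense sequence $\gamma_0=\operatorname{id},\gamma_1,\dots$ such that for each $i\ge1$ there is a $k<i$ with $\gamma_i^{-1}\gamma_k\in\mathcal U$. Let $F_0=F$ and $F_i=F_{i-1}\cap \gamma_iE$. Then
\[
F_{i-1}\subset F\cap \gamma_kE\subset \gamma_kD\subset \gamma_iO,
\]
and so $A^c(F_i)\le A^c(F_{i-1})$. Because $E$ is closed, the sets $F_i$ decrease to the set in (i). Lower semicontinuity proves (i). The proof of (ii) is the same, with the sequence chosen so that $\gamma_iK\subset \gamma_kT$.
\end{proof}

\begin{corollary}
\label{nonneg}
If $E\neq X$ is a $c$-supersolution, then $A^c(F)\ge 0$ for every $F\in\mathcal C(X)$ with $F\subset E$. If moreover $c>\Ch(X)$, then the radius of a ball contained in $E$ is bounded in terms of $X$ and $c$.
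\end{corollary}

\begin{proof}
By transitivity, we can choose $\mathcal K$ so that the intersection in Lemma \ref{slide}(i) is empty. This proves the first claim. If $c>\Ch(X)$, then every large enough ball contains a set of negative energy.
\end{proof}

Give $G$ a right invariant Riemannian metric and let $\mathcal K_t$ be the closed ball of radius $t$ about the identity. Define
\[
E^{-t}=\bigcap_{\gamma\in\mathcal K_t}\gamma E,\qquad T^{+t}=\bigcup_{\gamma\in \mathcal K_t}\gamma T .
\]
Under the map $\gamma\mapsto\gamma o$, these sets lift to the inner and outer parallel sets of the lifts of $E$ and $T$. Positive level sets of a distance function have measure zero. So if $E$ and $T$ are bounded and their boundaries have measure zero, both families are $L^1$-continuous for $t\ge 0$. Moreover, $E^{-t}$ is empty for large $t$, while $T^{+t}$ exhausts $X$ if $T\ne\emptyset$.

\subsection{Non-existence}

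\begin{lem}
\label{unstable}
Let $\Sigma$ be a closed, immersed $c$-CMC with $c>0$. Then there is a function $\phi>0$ on $\Sigma$ with $J\phi>0$.
\end{lem}

\begin{proof}
We can assume $\Sigma$ is connected. By transitivity there is a $Z\in\mathfrak g$ with $u_Z\not\equiv0$. Since $c\int_\Sigma u_Z=\int_\Sigma\div_\Sigma Z=0$, the Jacobi field $u_Z$ changes sign. Hence the first eigenvalue of $-J$ is negative, and we take $\phi$ to be the first eigenfunction.
\end{proof}

The normal graph of $t\phi$ has mean curvature $c-tJ\phi+O(t^2)$. This is smaller than $c$ for small $t>0$ and larger than $c$ for small $t<0$.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $a>\max_\Sigma|H|$, and let $T$ be an $a$-subsolution from Lemma \ref{tube}. Lemma \ref{slide}(ii) gives $P(T^{+t})\le a|T^{+t}|+A^a(T)$. Since $|T^{+t}|\to\infty$, it follows that $\Ch(X)\le a$. This proves the first claim. For the second, apply the first to the normal graph of $t\phi$ with $t>0$ small.
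\end{proof}

\section{CMCs in Homogeneous Manifolds}
\label{cmc}

\subsection{Set Up}
From now on $X$ is simply connected, $3\le n+1\le 7$, and $c>\Ch(X)$ is fixed. We first compare the energy of an arbitrary solution with the width.

\begin{prop}
\label{energy}
Let $\Omega$ be an almost embedded domain whose boundary $\Sigma$ is a $c$-CMC. Then $A^c(\Omega)\ge\omega(c)$, and the inequality is strict unless $\Sigma$ is embedded.
\end{prop}

\begin{proof}
For a small smooth function $w$ on $\Sigma$, the normal graph $\Sigma_w$ bounds an immersed compact domain. Let $\mu_w$ be the multiplicity function of this domain, and set
\[
\Omega[w]=\{\mu_w\ge1\},\qquad \mathcal G(w)=\area(\Sigma_w)-c\int_X\mu_w.
\]
Then $\mathcal G(0)=A^c(\Omega)$. The coarea formula gives $\mathcal G(w)\ge\sum_{k\ge1}A^c(\{\mu_w\ge k\})$. The sets with $k\ge2$ have small volume, so (\ref{small}) implies
\begin{equation}
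\label{overlap}
A^c(\Omega[w])\le \mathcal G(w)-\tfrac12P(\{\mu_w\ge2\}).
\end{equation}
The functional $\mathcal G$ is critical at $0$, with second variation $Q(w)=-\int_\Sigma wJw$. Let $\phi$ be given by Lemma \ref{unstable} and let $\tau>0$ be small. Then $\mathcal G(t\phi)<A^c(\Omega)$ for $0<|t|\le\tau$.

We extend the family $\Omega[t\phi]$, $|t|\le\tau$, in both directions. The closure $E$ of $\Omega[-\tau\phi]$ is a smooth domain with $H>c$. By Lemma \ref{slide}(i), the sets $E^{-t}$ join it to $\emptyset$ with energy at most $A^c(E)<A^c(\Omega)$.

At the other end, $\Sigma_{\tau\phi}$ satisfies $0<H<a$ for some $a<c$. Let $T$ be a thin tube about $\Sigma_{\tau\phi}$ which is an $a$-subsolution. Moving $\Sigma_{\tau\phi}$ through its outer parallel hypersurfaces joins $\Omega[\tau\phi]$ to $F=\Omega[\tau\phi]\cup T$. By (\ref{overlap}), the supremum of the energy along the way is less than $A^c(\Omega)$ if $T$ is thin enough. Continue with $F_t=F\cup T^{+t}$. By Lemma \ref{slide}(ii),
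\[
A^c(F_t)=A^a(F_t)-(c-a)|F_t|\le A^c(F)-(c-a)|F_t\setminus F|,
\]
and this tends to $-\infty$. Altogether we get $\omega(c)\le A^c(\Omega)$.

Now suppose that two sheets of $\Sigma$ touch at $p$. Points have zero capacity because $n\ge 2$. So there is a smooth function $\phi_0$ which vanishes near $p$ on both sheets, and which is so close to $\phi$ in $H^1$ that $Q<0$ on the segment from $\phi_0$ to $\phi$. Decrease $\tau$ so that $\mathcal G(tw)<A^c(\Omega)$ for all $w$ on this segment and all $0<|t|\le\tau$.

On one of the two sheets let $b(x)=r^2\chi(x/r)$ in normal coordinates at $p$, where $\chi\ge0$ is a bump function with $\chi(0)=1$. For small $r$ the supports of $b$ and $\phi_0$ are disjoint. Therefore
\[
\mathcal G(t\phi_0+sb)\le \mathcal G(t\phi_0)+Cr^{n+2}\quad\text{for } |t|\le\tau,\ s\in[0,1].
\]
The gap between the two sheets is $O(|x|^2)$. So when $s=1$, the set $\{\mu\ge2\}$ contains a region lying over an $n$-disc of radius $r/C$, and its perimeter is at least $r^n/C$. Replace the middle of the previous path by $\Omega[w]$, where $w$ follows the broken line
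\[
-\tau\phi\ \to\ -\tau\phi_0\ \to\ -\tau\phi_0+b\ \to\ \tau\phi_0+b\ \to\ \tau\phi_0\ \to\ \tau\phi .
\]
By (\ref{overlap}), the energy on the third segment is at most $A^c(\Omega)+Cr^{n+2}-r^n/C$. On the other segments it is at most $A^c(\Omega)-\kappa+Cr^{n+2}$, where $\kappa>0$ does not depend on $r$. Taking $r$ small gives $\omega(c)<A^c(\Omega)$.
\end{proof}

\subsection{The Approximate Problems}
Fix a number $a\in(c,c+1)$ at which $\omega$ is differentiable, and a small number $\sigma>0$. Choose a path $\{E_t\}$ from $\emptyset$ to a set with $A^a(E_1)<0$, such that $\sup_t A^a(E_t)\le\omega(a)+\sigma/2$.

Let $\rho\colon X\to[0,\infty)$ be a smooth proper function whose derivatives of every positive order are bounded. It can be obtained by mollifying the distance to $o$. Let $\zeta\colon \R\to[0,1]$ be a smooth non-decreasing function which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Choose $R$ so large that the path lies in $\{\rho<R\}$, and choose a compact, connected, smooth domain $W\supset\{\rho\le R+3\}$. Embed $W$ isometrically in a closed, connected Riemannian manifold $(N^{n+1},g)$.

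Define the cutoff $f=\zeta(\rho-R)$ on $W$, and extend it by $1$ to $N$. Let $Y$ be a vector field on $N$ with $|Y|\le1$ which equals the outward normal on $\bd W$. Finally choose a smooth function $k$ on $N$ such that
\begin{itemize}
\item[(a)] $k>f$ on $N$, and $k>a+1+3|\div Y|$ on $\cl{N\setminus W}$;
\item[(b)] $\int_N (k-a-1)>\omega(a)+1$;
\item[(c)] $k-f$ has $C^{m}$ norm less than $\sigma$ on $\{\rho\le R+2\}$, where $m=\lceil1/\sigma\rceil$;
\item[(d)] $2\int_{\{\rho<R\}}k<\min\{\sigma/2,|A^a(E_1)|\}$.
\end{itemize}
These conditions are open in $k$.

\begin{defn}
For $t\in[0,1]$ and Caccioppoli sets $E\subset N$, let
\[
\mathcal A_t(E)=P(E)-(a+t\sigma)|E|+(2-t)\left(\int_{\bd^*E}f+\int_Ek\right).
\]
Let $L(t)$ be the infimum of $\sup\mathcal A_t$ over paths in $N$ from $\emptyset$ to $E_1$.
\end{defn}

Thus $\mathcal A_t$ is the functional $A^{h_t}$ for the metric $g_t$, where
\[
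g_t=(1+(2-t)f)^{2/n}g,\qquad h_t=\frac{a+t\sigma-(2-t)k}{(1+(2-t)f)^{(n+1)/n}}.
\]
It decreases with $t$, and
\begin{equation}
\label{deriv}
-\bd_t\mathcal A_t(E)=\sigma|E|+\int_{\bd^* E}f+\int_Ek.
\end{equation}

\begin{lem}
\label{widths}
The function $L$ is non-increasing, and $\omega(a+\sigma)\le L(t)\le\omega(a)+\sigma$.
\end{lem}

\begin{proof}
Monotonicity is clear. The upper bound follows from (d) by testing with $\{E_t\}$. Outside $W$ the area is weighted by the constant $3-t$. So the divergence theorem and (a) give
\[
\mathcal A_t(E)-\mathcal A_t(E\cap W)\ge\int_{E\setminus W}\big[(3-t)\div Y+(2-t)k-a-t\sigma\big]\ge0.
\]
Also $\mathcal A_t(E\cap W)\ge A^{a+\sigma}(E\cap W)$. Intersecting a path in $N$ with $W$ therefore proves the lower bound.
\end{proof}

The next lemma lets us read off the quantity (\ref{deriv}) from the width. The argument is that of Marques, Neves, and Song \cite{MNS}.

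\begin{lem}
\label{generic}
For a generic choice of $k$ and almost every $t\in[0,1]$, there is an almost embedded domain $\widetilde\Omega\subset N$, whose boundary is an $h_t$-PMC for $g_t$ of index at most one, such that
\[
\mathcal A_t(\widetilde\Omega)=L(t),\qquad \bd_t\mathcal A_t(\widetilde\Omega)=L'(t).
\]
\end{lem}

\begin{proof}
Let $k$ vary in a separable Banach space of smooth functions which is dense in $C^\infty(N)$. For each $t$, varying $k$ changes $h_t$ by a nowhere vanishing multiple of the variation. Admissibility is a transversality condition on jets. By parametric transversality and Sard's theorem, for generic $k$ the function $h_t$ is admissible for $g_t$ for almost every $t$. By (b), (d), and Lemma \ref{widths} we have $\mathcal A_t(E_1)<0<L(t)<\mathcal A_t(N)$. So Theorem \ref{zz} gives a solution at level $L(t)$ for these $t$.

Consider the triples $(k,t,\Sigma)$ where $\Sigma$ is a closed, immersed $h_t$-PMC for $g_t$, and no non-zero Jacobi field on $\Sigma$ is $L^2$-orthogonal to the restrictions of all functions on $N$. The last condition is open, and it holds when $\Sigma$ is embedded outside a null set. It says that the linearized equation is surjective when $k$ is allowed to vary. As in White \cite{Wh}, these triples form a separable Banach manifold, and the projection to $k$ is Fredholm of index one. By the Sard--Smale theorem, the fiber over a generic $k$ is a one dimensional manifold. Almost every $t$ is a regular value of the function $t$ on this fiber.

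Consequently, for almost every $t$ the min-max solution lies on one of countably many smooth branches of critical points parametrized by $t$. Let $e_i(t)$ be the energy along the $i$th branch, with the enclosed region counted with multiplicity. Since the branch consists of critical points, $e_i'=\bd_t\mathcal A_t$. A point where $L=e_i$ and $L'$ exists but differs from $e_i'$ is isolated in $\{L=e_i\}$. There are only countably many such points, and the lemma follows.
\end{proof}

We can now extract the approximate solutions.

\begin{prop}
\label{approx}
There are almost embedded domains $\Omega_j\subset X$ such that:
\begin{itemize}
\item[(i)] $c<H\le c+1/j$ on $\bd\Omega_j$;
\item[(ii)] $\limsup_j A^c(\Omega_j)\le\omega(c)$;
\item[(iii)] $\bd\Omega_j$ is an $h_j$-PMC of index at most one for a metric $e^{\lambda_j}g$. The functions $h_j$ and $\lambda_j$ are defined within a fixed distance of $\Omega_j$ and are uniformly bounded there in every $C^m$. Moreover, $|\lambda_j|+|\nabla\lambda_j|\to0$ uniformly on $\bd\Omega_j$.
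\end{itemize}
\end{prop}

\begin{proof}
Keep $a$ fixed and put $V=|\omega'(a)|+3$. For small $\sigma$, Lemma \ref{widths} gives
\[
\int_0^1|L'(t)|\,dt\le \omega(a)+\sigma-\omega(a+\sigma)\le (V-1)\sigma.
\]
So we can choose $t$ as in Lemma \ref{generic} with $|L'(t)|\le V\sigma$. By (\ref{deriv}), the corresponding solution satisfies
\begin{equation}
\label{entropy}
|\widetilde\Omega|\le V,\qquad \int_{\bd\widetilde\Omega}f+\int_{\widetilde\Omega}k\le V\sigma.
\end{equation}

This keeps $\widetilde \Omega$ out of almost all of the transition region. Indeed, in $\{\rho<R+2\}$ the mean curvature of $\bd\widetilde\Omega$ with respect to $g$ is bounded independently of $R$ and $\sigma$. Let $x$ be a point in the closure of $\widetilde\Omega$ with $\rho(x)\le R+3/2$ and $f(x)=\eta>0$. Then $k\ge f\ge\eta/2$ on a ball of radius $\eta/C$ about $x$. The concentric half ball either lies in $\widetilde\Omega$ or meets $\bd\widetilde\Omega$. Using the monotonicity formula in the second case, (\ref{entropy}) gives $\eta^{n+2}\le CV\sigma$.

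Hence for small $\sigma$ the closure of $\widetilde\Omega$ misses $\{R+1\le\rho\le R+3/2\}$. Let $\Omega=\widetilde\Omega\cap\{\rho<R+1\}$, regarded as a subset of $X$. On the rest of $\widetilde\Omega$ we have $k\ge f=1$, so the perimeter and volume of the rest are at most $V\sigma$. It follows from (\ref{entropy}) that
\[
|A^a(\Omega)-L(t)|\le CV\sigma .
\]
Now let $\sigma\to0$. Then $A^a(\Omega)\to\omega(a)>0$, and in particular $\Omega\neq\emptyset$. Also $f\to0$ uniformly on $\bd\Omega$. The same holds for $\nabla f$, since $f\ge0$ has bounded Hessian. By (c), $H\to a$ uniformly on $\bd\Omega$.

Finally we choose $a$. The function $\omega'$ is integrable on $(c,c+1)$, while $1/(a-c)$ is not. So there are points of differentiability $a_j\searrow c$ with $(a_j-c)|\omega'(a_j)|\to0$. Let $\Omega_j$ be the domain above for $a=a_j$ and a sufficiently small $\sigma=\sigma_j$. After passing to a subsequence, (i) and (iii) hold. Moreover,
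\[
A^c(\Omega_j)=A^{a_j}(\Omega_j)+(a_j-c)|\Omega_j|\le\omega(c)+o(1)+(a_j-c)\big(|\omega'(a_j)|+3\big),
\]
which gives (ii).
\end{proof}

\subsection{The Volume Bound}
This section is devoted to the following estimate.

\begin{prop}
\label{volume}
The domains in Proposition \ref{approx} satisfy $\sup_j|\Omega_j|<\infty$.
\end{prop}

Suppose instead that $|\Omega_j|\to\infty$ along a subsequence. We pass to further subsequences without comment.

Push $\bd\Omega_j$ inward by a distance which tends to zero sufficiently fast. This gives compact smooth domains $D_j$ with $H>c$, with $|D_j|\to\infty$, and with $A^c(D_j)\le\Lambda$ for a constant $\Lambda$. Each $D_j$ is a $c$-supersolution. For a ball $B$, Corollary \ref{nonneg} gives $A^c(D_j\setminus B)\ge0$, and hence
\[
P(D_j;B)\le\Lambda+P(B)+c|B|.
\]
So the hypersurfaces $\bd\Omega_j$ have uniform local area bounds. By Theorem \ref{cpt}(i), there are points $q_j$ such that $\bd\Omega_j$, and therefore $\bd D_j$, has uniformly bounded curvature outside $B_1(q_j)$.

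Outside $B_2(q_j)$, two sheets of $\bd D_j$ with $D_j$ between them stay a definite distance apart. To see this, write two such sheets which come very close as graphs over a disc of fixed size, with difference $w>0$. At a minimum point of $w+\theta|x|^2$, the sum of the two mean curvatures is at most $C\theta+o(1)$. For small $\theta$ this contradicts $H>c$. Thus, near any point of $D_j$ far from $q_j$ and at a fixed scale, the local component of $D_j$ is bounded by at most one graph. Sheets may still approach each other from the outside.

The next lemma is the second use of monotonicity.

\begin{lem}
\label{almostmin}
There are compact $c$-supersolutions $E_j\subset D_j$ with $|E_j|\to\infty$, and numbers $\eps(v)$ tending to $0$ as $v\to\infty$, with the following properties.
\begin{itemize}
\item[(i)] For each positive integer $v$,
\[
\limsup_{j\to\infty}\ \sup\big\{A^c(E_j)-A^c(F):\ F\subset E_j,\ |F|\ge v\big\}\le\eps(v).
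\]
\item[(ii)] The boundary of $E_j$ is $C^{1,\alpha}$, and $c\le H\le c+o(1)$ in the weak sense.
\item[(iii)] In a coordinate cylinder of fixed size about any $x\in\bd E_j\setminus B_3(q_j)$, the component of $E_j$ containing $x$ is the subgraph of a function with uniformly bounded $C^{1,\alpha}$ norm.
\end{itemize}
\end{lem}

\begin{proof}
Let $m_j(v)=\min\{A^c(F): F\subset D_j,\ |F|\ge v\}$ for $v\le|D_j|$. This is non-decreasing in $v$, and it lies in $[0,\Lambda]$ by Corollary \ref{nonneg}. We can assume that $m_j(v)\to m(v)$ for each integer $v$. Let $m_\infty=\lim_{v\to\infty}m(v)$ and $\eps(v)=m_\infty-m(v)$. Choose integers $v_j\to\infty$ so slowly that $2v_j\le|D_j|$ and $m_j(2v_j)\to m_\infty$. Let $E_j$ minimize
\[
A^c(F)+\frac{\Lambda+1}{v_j}\,\big(2v_j-|F|\big)_+
\]
among subsets of $D_j$. The minimum is at most $m_j(2v_j)\le\Lambda$. Hence $|E_j|>v_j$ and $A^c(E_j)\le m_j(2v_j)$, which proves (i).

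Intersecting a local competitor with the smooth domain $D_j$ increases its perimeter by at most a constant times the volume removed. So $E_j$ is an almost minimizer of perimeter. Since $n+1\le7$, its boundary is $C^{1,\alpha}$; see \cite[Part III]{Mg}. We take $E_j$ to be closed. Outside $B_3(q_j)$, apply the same argument in each local component of $D_j$ separately. The constants are then independent of $j$, and this gives (iii).

The penalty does not increase with volume. So $A^c(E_j)\le A^c(F)$ whenever $E_j\subset F\subset D_j$. If $F$ lies in a small neighborhood of $D_j$, then (\ref{submod}) gives
\[
A^c(F\cap E_j)\le A^c(F\cap D_j)+A^c(E_j)-A^c\big((F\cap D_j)\cup E_j\big)\le A^c(F).
\]
Thus $E_j$ is a $c$-supersolution, and in particular $H\ge c$. All inward variations are allowed in the minimization, so $H\le c+(\Lambda+1)/v_j$.
\end{proof}

\begin{defn}
A \emph{leaf} is a complete, connected, immersed hypersurface $\Sigma$, with unit normal $\nu$, which is a subsequential pointed $C^1$ limit of $(\gamma_j\bd E_j,\gamma_jx_j)$. Here $\gamma_j\in G$, $x_j\in\bd E_j$, and $\dist(x_j,q_j)\to\infty$.
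\end{defn}

Leaves exist because $|E_j|\to\infty$. By Lemma \ref{almostmin} and elliptic regularity, they are smooth $c$-CMCs with uniform bounds on all derivatives of the second fundamental form. The family of leaves is invariant under $G$. By a diagonal argument, it is also closed under pointed limits.

By Lemma \ref{almostmin}(iii), there is a small $r_0>0$ such that the \emph{inner collar}
\[
\{\exp_p(-s\nu):\ p\in\Sigma,\ 0<s<r_0\}
\]
of every leaf is embedded and disjoint from $\Sigma$. Each compact subset of the collar lies in $\gamma_jE_j$ for large $j$. The parallel hypersurfaces in the collar are properly embedded. They separate $X$, since $X$ is simply connected. Let $U(\Sigma)$ be the union of their inner sides. This is the component of $X\setminus\Sigma$ which contains the collar.

Fix $c'\in(\Ch(X),c)$. The parallel hypersurfaces close to $\Sigma$ have $H>c'$, so Corollary \ref{nonneg} gives
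\begin{equation}
\label{inradius}
\dist(x,\Sigma)\le C\quad\text{for every leaf $\Sigma$ and every } x\in U(\Sigma).
\end{equation}

\begin{lem}
\label{noncompact}
Every leaf is unbounded.
\end{lem}

\begin{proof}
A bounded leaf $\Sigma$ is compact. By (\ref{inradius}), $U(\Sigma)$ is then bounded. It is an almost embedded domain, since two oppositely oriented $c$-CMC sheets can only touch in a null set. A component of $\gamma_j\bd E_j$ converges to $\Sigma$ in $C^1$, and it encloses a region $U_j$ which converges to $U(\Sigma)$. The adjacent component $E_j^0$ of $\gamma_jE_j$ lies in $U_j$. By Proposition \ref{energy},
\[
A^c(E_j^0)\ge A^c(U_j)\to A^c(U(\Sigma))\ge\omega(c)>0.
\]
Removing $E_j^0$ lowers the energy by a definite amount and the volume by a bounded amount. This contradicts Lemma \ref{almostmin}(i).
\end{proof}

The space of leaves pointed at $o$ is compact. By Zorn's lemma, there is a minimal non-empty family of leaves $\mathcal M$ which is $G$-invariant and closed under pointed limits. For $\Sigma\in\mathcal M$, consider the subalgebra
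\[
\mathfrak s(\Sigma)=\{Z\in\mathfrak g:\ u_Z\equiv0\text{ on }\Sigma\}.
\]
Its dimension is $G$-invariant and upper semicontinuous. By minimality, the dimension is constant on $\mathcal M$. It follows that $\mathfrak s(\Sigma)$ varies continuously under pointed limits in $\mathcal M$.

\begin{lem}
\label{cross}
There are constants $R_0,\kappa>0$ with the following property. Let $\Sigma\in\mathcal M$ be pointed at $o$ and let $Z\perp\mathfrak s(\Sigma)$. Then on the intrinsic ball $B^\Sigma_{R_0}(o)$,
\[
\max u_Z\ge\kappa|Z|\qquad\text{and}\qquad\min u_Z\le-\kappa|Z|.
\]
\end{lem}

\begin{proof}
Let $\mathcal M'\subset\mathcal M$ consist of the leaves which admit a $Z\in\mathfrak g$ with $u_Z\ge0$ and $u_Z\not\equiv0$. By compactness and the continuity of $\mathfrak s$, it is enough to show that $\mathcal M'$ is empty. This family is $G$-invariant. It is also closed, since $Z$ can be taken to be a unit vector orthogonal to $\mathfrak s(\Sigma)$. So if it is non-empty, then $\mathcal M'=\mathcal M$.

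Consider the supremum of $\dist(x,\Sigma)$ over $\Sigma\in\mathcal M$ and $x\in U(\Sigma)$. It is finite by (\ref{inradius}). It is also attained. Indeed, take a maximizing sequence and point each leaf at a nearest point. In the limit we get an open ball which misses the limit leaf and meets its inner collar, and which therefore lies on its inner side.

Let $(\Sigma,x)$ attain the supremum, and suppose $\Sigma\in\mathcal M'$. The corresponding Jacobi field $u_Z$ is positive by the strong maximum principle. At each point of $\Sigma$ nearest to $x$, the normal $\nu$ points away from $x$. So flowing $\Sigma$ along $Z$ for a short time increases its distance from $x$. This is a contradiction.
\end{proof}

We would like to contradict Lemma \ref{almostmin}(i) by intersecting $E_j$ with nearby copies that cross it. The difficulty is that an isometry which is close to the identity at one point may move distant points very far, so the intersection may have small volume. We deal with this by watching many points at once, and stopping as soon as the leaf has moved a definite amount near one of them.

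\begin{proof}[Proof of Proposition \ref{volume}]
\emph{Step 1: Nearby images of a leaf.} Let $\Sigma\in\mathcal M$ be pointed at $o$, and write $B=B^\Sigma_{R_0+1}(o)$. If $\delta>0$ is small and $|Z|\le\delta$, then a piece of $\exp(Z)\Sigma$ is the normal graph over $B$ of a function
\begin{equation}
\label{graph}
w_Z=u_Z+O(\delta^2),
\end{equation}
uniformly in $\Sigma$. We fix $\delta$ small in terms of $R_0$, $\kappa$, and $r_0$.

Let $S$ be the connected Lie subgroup of $G$ with Lie algebra $\mathfrak s(\Sigma)$. Since $\Sigma$ is complete, $S$ preserves $\Sigma$ and its inner collar. The map $(Z,s)\mapsto\exp(Z)s$ is a local diffeomorphism at all points with $Z\perp\mathfrak s(\Sigma)$, $|Z|\le\delta$, and $s\in S$. It commutes with right multiplication by $S$. Hence any continuous curve in $G$ starting at the identity can be written continuously as
\begin{equation}
\label{split}
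\exp(Z(t))\,s(t),\qquad Z(t)\perp\mathfrak s(\Sigma),\quad s(t)\in S,\quad Z(0)=0,
\end{equation}
up to the first time that $|Z(t)|=\delta$.

\emph{Step 2: A large intersection.} Fix $\Sigma\in\mathcal M$ and a large integer $\ell$. By Lemma \ref{noncompact}, there are points $x_1,\dots,x_\ell\in\Sigma$ at mutual distance at least $10r_0$ in $X$. Let $y_i=\exp_{x_i}(-r_0\nu/2)$, so that $B_{r_0/3}(y_i)$ lies in the inner collar. Choose $\beta_i\in G$ with $\beta_ix_i=o$. Also choose a curve $\gamma(t)$ in $G$, $t\in[0,1]$, with $\gamma(0)=\operatorname{id}$ and $\gamma(1)y_1=x_1$.

Apply (\ref{split}) to the leaf $\beta_i\Sigma$ and the curve $\beta_i\gamma(t)\beta_i^{-1}$, and call the first factor $\exp(Z_i(t))$. While $|Z_1(t)|\le\delta$, the leaf $\gamma(t)\Sigma$ passes within $C\delta$ of $x_1$. But $\gamma(1)\Sigma$ misses $B_{r_0/3}(x_1)$. So there is a first time $t_*$ at which
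\[
\max_{1\le i\le\ell}|Z_i(t_*)|=\delta.
\]
For $t\le t_*$ and every $i$, the inner collar of $\gamma(t)\Sigma$ contains $\cl B_{r_0/4}(y_i)$.

Move the sets $E_j$ by isometries so that $\Sigma$ is a limit of their boundaries. Only a compact part of $\Sigma$ and its collar is involved in the previous paragraph. Therefore, for $j$ large depending on $\ell$, the set
\[
F_j=\bigcap_{0\le t\le t_*}\gamma(t)E_j
\]
contains all the balls $B_{r_0/4}(y_i)$. Thus $|F_j|\ge\ell/C$. On the other hand, $A^c(F_j)\le A^c(E_j)$ by Lemma \ref{slide}(i).

For each $\ell$, choose $j=j(\ell)$ very large. Choose an index $i$ with $|Z_i(t_*)|=\delta$, and set
\[
\Sigma^\ell=\beta_i\Sigma,\qquad F^\ell=\beta_iF_j,\qquad \mathcal Z^\ell=\{Z_i(t):0\le t\le t_*\}.
\]
By Lemma \ref{almostmin}(i), there are numbers $\eps_\ell\to0$ such that
\begin{equation}
\label{nogain}
A^c(F^\ell)\le A^c(F)+\eps_\ell\quad\text{whenever } F\subset F^\ell\text{ and }|F^\ell\setminus F|\le1.
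\end{equation}

\emph{Step 3: The limit of the intersections.} Let $\ell\to\infty$. We can assume that $(\Sigma^\ell,o)$ converges to $(\Sigma^\infty,o)$ with $\Sigma^\infty\in\mathcal M$. We can also assume that $\mathcal Z^\ell$ converges in the Hausdorff sense to a compact set $\mathcal Z\subset\mathfrak s(\Sigma^\infty)^\perp$. This set lies in the closed ball of radius $\delta$. It contains $0$ and a vector $Z_1$ with $|Z_1|=\delta$. On the ball $B\subset \Sigma^\infty$ define
\[
\varphi=\min_{Z\in\mathcal Z}w_Z.
\]
We claim that the graph of the Lipschitz function $\varphi$ satisfies $H\le c$ weakly.

For $t\le t_*$, a sheet of $\beta_i\gamma(t)\bd E_j$ is the normal graph of a function $w^\ell_t$ over the corresponding ball in $\Sigma^\ell$. These functions are uniformly bounded in $C^{1,\alpha}$. By the choice of $j(\ell)$, we can assume that $w^\ell_t-w_{Z_i(t)}\to0$ uniformly. Hence $\varphi^\ell=\min_tw_t^\ell$ converges uniformly to $\varphi$. The gradients converge almost everywhere. Indeed, at a point where all these functions are differentiable, any limit of $\nabla\varphi^\ell$ is the gradient of a $C^1$ function touching $\varphi$ from above.

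Now work over a small disc $\Delta\subset B$, in normal coordinates. By Lemma \ref{almostmin}(iii), each set $\beta_i\gamma(t)E_j$ contains a layer of definite thickness below the graph of $w^\ell_t$. It misses some open layer above that graph. So one local component of $F^\ell$ is exactly the subgraph of $\varphi^\ell$. Let $\mathcal G_\Delta$ denote the area of a graph over $\Delta$ minus $c$ times the signed volume under it. Lowering the graph of $\varphi^\ell$ and using (\ref{nogain}), we find
\[
\mathcal G_\Delta(\varphi^\ell)\le\mathcal G_\Delta(\varphi^\ell-\psi)+\eps_\ell
\]
for all small $\psi\in C_c^\infty(\Delta)$ with $\psi\ge0$. By dominated convergence, $\mathcal G_\Delta(\varphi)\le\mathcal G_\Delta(\varphi-\psi)$. This proves the claim.

\emph{Step 4: The contradiction.} Choose $Z_*\in\mathcal Z$ with $w_{Z_*}(o)=\varphi(o)$. The graph of $w_{Z_*}$ has $H=c$. So $w_{Z_*}-\varphi$ is a non-negative weak supersolution of a linear, uniformly elliptic equation in divergence form with bounded coefficients. It vanishes at $o$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, it vanishes on all of $B$. In particular,
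\[
w_{Z_*}\le w_0=0\qquad\text{and}\qquad w_{Z_*}\le w_{Z_1}\qquad\text{on } B.
\]
By (\ref{graph}), both $u_{Z_*}$ and $u_{Z_*-Z_1}$ are at most $C\delta^2$ on $B$. Lemma \ref{cross} now gives
\[
\delta=|Z_1|\le|Z_*|+|Z_*-Z_1|\le 2C\delta^2/\kappa.
\]
This is false for small $\delta$, and the proposition follows.
\end{proof}

\subsection{Finding the CMC}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega_j$ be the domains from Proposition \ref{approx}. Their volumes are bounded by Proposition \ref{volume}. Since $P(\Omega_j)=A^c(\Omega_j)+c|\Omega_j|$, their perimeters are bounded too.

Each connected component of $\cl\Omega_j$ has non-negative energy. This follows by pushing its boundary inward and applying Corollary \ref{nonneg}. So we can discard all but one component and keep the conclusions of Proposition \ref{approx}. By the monotonicity formula, a unit ball centered at a point of $\cl\Omega_j$ contains a definite amount of either the volume or the perimeter of $\Omega_j$. Hence the diameters are bounded. After applying isometries, all the domains $\Omega_j$ lie in a fixed ball.

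Along a subsequence, $\lambda_j$ and $h_j$ converge smoothly near the Hausdorff limit of $\bd\Omega_j$. On this limit set we have $\lambda_\infty=0$, $\nabla\lambda_\infty=0$, and $h_\infty=c$. By Theorem \ref{cpt}(ii), a subsequence of $\Omega_j$ converges to an almost embedded domain $\Omega$, and $\bd\Omega$ is a $c$-CMC for the original metric $g$. Lower semicontinuity gives $A^c(\Omega)\le\omega(c)$. Proposition \ref{energy} then shows that $A^c(\Omega)=\omega(c)$ and that $\bd\Omega$ is embedded.
\end{proof}

The proof also identifies the solution variationally.

\begin{corollary}
Let $X$ and $c$ be as in Theorem \ref{main}. Among almost embedded domains bounded by a $c$-CMC, the infimum of $A^c$ equals $\omega(c)$ and is attained. Every minimizer has embedded boundary.
\end{corollary}

\end{document}
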